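# Limits of isometries between Lorentzian metrics and the D'Ambra–Gromov properness conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe how a sequence of isometries between $C^1$-convergent Lorentzian metrics on a closed manifold can diverge. It blows up on a compact set laminated by totally geodesic lightlike hypersurfaces and converges elsewhere. The lamination is a foliation if a limit metric is complete or one sequence of metrics is constant. The $C^1$ hypothesis cannot be weakened to $C^{0,a}$ with $a<1$. This corrects and extends a theorem of Mounoud, which asserts a foliation for all $C^2$-convergent sequences. We show that the diffeomorphism group never acts properly on the space of Lorentzian metrics, disproving a conjecture of D'Ambra and Gromov. In every dimension at least six there are simply connected examples with blow-up at every point.

## 1. Introduction

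Throughout, $M$ is a closed connected manifold of dimension $m\ge2$, and $\mathcal L(M)$ is its space of smooth Lorentzian metrics, assumed nonempty. Norms refer to an auxiliary Riemannian metric.

A **$C^k$ system** ($1\le k\le\infty$) consists of Lorentzian metrics $g_n\to g$ and $h_n\to h$, converging in $C^k$ to Lorentzian limits, and $C^{k+1}$ diffeomorphisms $\varphi_n$ with $\varphi_n^*h_n=g_n$. It is **divergent** if $\sup_M\|D\varphi_n\|\to\infty$. The action of $\mathrm{Diff}(M)$ is non-proper exactly when a divergent system exists.

Following Zeghib, a vector $v$ is **approximately stable** if there are $v_n\to v$ in $TM$ with $D\varphi_nv_n$ bounded. It is **strongly** so if one can have $|D\varphi_nv_n|\to0$.

### Previous results

D'Ambra [D] proved that a closed simply connected analytic Lorentzian manifold has compact isometry group. D'Ambra and Gromov [DG] conjectured that for simply connected $M$ the action of $\mathrm{Diff}(M)$ on $\mathcal L(M)$ is proper in the $C^2$ topology; see also [Z1, Question 2.10].

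Zeghib [Z1] proved that the approximately stable vectors of a divergent sequence of isometries of one metric form, after extraction, the tangent bundle of a Lipschitz foliation by totally geodesic lightlike hypersurfaces. Mounoud's main theorem [M1, Theorem 2.2] asserts the same for all divergent $C^2$ systems. He deduces properness for $S^{4j+1}$ and for 3-manifolds not covered by $\mathbb R^3$. Similar statements are announced in [Z1, Theorems 2.12–2.13], and the conjecture for analytic metrics is announced as a theorem in the introduction of [Z2].

Later, Mounoud [M2] used [M1] to obtain properness on an open dense set of metrics, and Frances [F1, F2] developed the theory for a single metric. The quotient $\mathcal L(M)/\mathrm{Diff}(M)$ is known to be non-Hausdorff at flat tori [M1].

### The foliation statement needs correcting

We write metrics as quadratic forms and put $S^1=\mathbb R/\mathbb Z$. Consider a principal circle bundle with connection form $\alpha$ over a Riemannian manifold $(B,\gamma)$. For a function $s\ge0$ and a 1-form $\omega$ on $B$, set
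$$H(s,\omega)=\gamma+\alpha\,\omega-s\,\alpha^2 .$$
Completing the square shows that this is Lorentzian wherever $(s,\omega)\ne0$. For $w:B\to\mathbb R$, let $\tau_w$ rotate the fibre over $b$ by $w(b)$, so that $\tau_w^*\alpha=\alpha+dw$. If $\omega=s\,dw$, then
$$\tau_w^*H(s,\omega)=\gamma+(\alpha+dw)(-s\alpha)=H(s,-\omega).\tag{1}$$
This is the transition between the two extensions of Misner or Taub–NUT space [HE, §5.8].

Take the Hopf bundle $S^{2j+1}\to\mathbb{CP}^j$, the function $u=|z_0|^2-\frac12$, and $w_n=n\arctan(nu)$. Then
$$\tau_{w_n}^*H(u^2+n^{-2},du)=H(u^2+n^{-2},-du).$$
Since $0$ is a regular value of $u$, this is a divergent $C^\infty$ system, and all its data are analytic. But $S^5$ has no lightlike foliation of codimension one (see §3).

So [M1, Theorem 2.2] and the announcements just quoted are false as stated. The gap is in [M1, Proposition 2.3], where a limit map is continued along geodesics whose images may be incomplete. Zeghib's foliation theorem for a single metric is unaffected.

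### New results

The **blow-up locus** of a system is $Z=\{x:\|D_x\varphi_n\|\to\infty\}$. Let $Z'$ be that of $(\varphi_n^{-1})$. A hypersurface is *totally geodesic* if its tangent bundle is parallel along it.

**Theorem A.** *Every $C^k$ system, $k\geq 1$, has a subsequence for which the following statements hold, together with their analogues for $(\varphi_n^{-1})$.*

1. *$Z$ is compact, and is nonempty if the system is divergent. Off $Z$, the maps $\varphi_n$ converge locally in $C^{k+1}$ to an isometry $\psi:(M\setminus Z,g)\to(M\setminus Z',h)$. If $Z\neq\emptyset$, then $\|D_x\psi\|\ge c/\operatorname{dist}(x,Z)$ for some $c>0$.*
2. *$Z$ has a Lipschitz lamination by totally geodesic lightlike hypersurfaces of $g$.*
3. *Over $Z$, the approximately stable vectors are those tangent to the leaves, and the strongly approximately stable vectors are those in the null lines of the leaves. If $v_n\to v$ and $v$ is transverse to a leaf, then $|D\varphi_nv_n|\to\infty$, and the directions of $D\varphi_nv_n$ accumulate only on null lines of leaves of $Z'$.*
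4. *If continuous functions satisfy $\sigma_n\to\sigma$ and $\sigma_n\circ\varphi_n\to\sigma'$ uniformly, then $\sigma'$ is constant along the null curves of the leaves.*
5. *Suppose that (a) one of $g,h$ is null, timelike or spacelike geodesically complete, or (b) one of the sequences $(g_n),(h_n)$ is constant. Then $Z=\emptyset$ or $Z=M$.*

Under (a) or (b) we thus obtain the conclusion of Mounoud's theorem with one derivative less. Case (b) includes Zeghib's theorem for metrics that are only $C^1$. The proof does not use the exponential map, which need not exist in this regularity.

**Theorem B.**

1. *Every $M$ carries a divergent $C^\infty$ system with $Z\cong S^1\times S^{m-2}$ whose limits are non-flat and not isometric. Hence $\mathrm{Diff}(M)$ never acts properly on $\mathcal L(M)$, and the quotient is never Hausdorff. If $m\ge3$, there is such a system in every component of $\mathcal L(M)$.*
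2. *If $m\ge3$ and $0<a<1$, there are smooth $g_n,h_n,\varphi_n$ with $\varphi_n^*h_n=g_n$, such that the metrics converge in $C^{0,a}$ to Lorentzian metrics and the blow-up locus of every subsequence is a circle.*

One might hope to rescue the conjecture by excluding only total blow-up, $Z=M$, which is the behaviour considered in [Z1, M1]. This also fails.

**Theorem C.** *For every $m\ge6$ there is a closed simply connected $m$-manifold with a $C^\infty$ system for which $Z=M$. There is none for $m\le4$.*

Several properness statements do survive.

**Corollary D.**

1. *Let $M$ be $S^{4j+1}$, $j\ge1$, or a 3-manifold not covered by $\mathbb R^3$. Then $\mathrm{Diff}(M)$ acts properly on the geodesically complete metrics, and every orbit in $\mathcal L(M)$ is $C^1$-closed. In particular, the quotient is $T_1$ but not Hausdorff.*
2. *If $m\ge3$, the action is proper on an invariant open dense subset of $\mathcal L(M)$.*

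Here properness, openness and density refer to the $C^\infty$ topology. Part 2 is stated in [M2], but the proof there uses [M1, Proposition 2.3].

We do not settle Theorem C for $m=5$, nor whether D'Ambra's theorem holds for smooth metrics.

## 2. Proof of Theorem A

Constants $C,c>0$ are independent of $n$. As in [Z1], we regard the unit timelike vectors at a point as a hyperbolic space. The main step is a first-order estimate in its Klein model.

### 2.1. The basic estimate

Choose a smooth line field timelike for $g$, and one timelike for $h$. For large $n$ they have local sections $T_n$ and $T_n'$ which are unit timelike for $g_n$ and $h_n$ respectively, and converge in $C^1$. The Riemannian metrics
$$\bar g_n(v)=g_n(v,v)+2g_n(T_n,v)^2,\qquad \bar h_n(v)=h_n(v,v)+2h_n(T'_n,v)^2$$
are uniformly equivalent to the auxiliary one.

Let $V_n=\pm\varphi_n^*T_n'$, with the sign chosen so that $g_n(V_n,T_n)\le-1$. Put
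$$\varepsilon_n=-1/g_n(V_n,T_n)\in(0,1],\qquad \ell_n=\varepsilon_nV_n,\qquad \theta_n=g_n(\ell_n,\cdot).$$
The function $\varepsilon_n$ is globally defined, and $\ell_n$ is defined up to sign. We have $\theta_n(T_n)=-1$, $\theta_n(\ell_n)=-\varepsilon_n^2$ and $1\le\bar g_n(\ell_n)\le2$. Moreover,
$$\bar h_n(D\varphi_nv)=g_n(v,v)+2\,\theta_n(v)^2/\varepsilon_n^2 .\tag{2}$$
In particular,
$$c/\varepsilon_n\le\|D\varphi_n\|\le C/\varepsilon_n,\tag{3}$$
where the lower bound comes from $v=T_n$. The corresponding function for $\varphi_n^{-1}$ satisfies $\varepsilon_n'\circ\varphi_n=\varepsilon_n$.

Let $\nabla^n$ be the Levi-Civita connection of $g_n$. The 1-forms $\kappa_n(v)=\theta_n(\nabla^n_vT_n)$ are uniformly bounded.

**Lemma 1.** *For every tangent vector $v$,*
$$|d\varepsilon_n(v)|+|\nabla^n_v\ell_n-\kappa_n(v)\ell_n|\le C\big(|\theta_n(v)|+\varepsilon_n|v|\big).\tag{4}$$

*Proof.* Let $W=\nabla^n_vV_n$. Up to sign, $D\varphi_nW$ is the $h_n$-covariant derivative of $T_n'$ along $D\varphi_nv$. Therefore $g_n(W,W)\le C|D\varphi_nv|^2$.

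Write $W=aV_n+W_0$ with $W_0\perp T_n$. Since $W\perp V_n$,
$$\bar g_n(W_0)=g_n(W_0,W_0)=g_n(W,W)-a^2 .$$
Hence $|a|+|W_0|\le C|D\varphi_nv|$. Differentiating the definitions gives
$$d\varepsilon_n(v)=\varepsilon_n(\kappa_n(v)-a),\qquad \nabla^n_v\ell_n=\kappa_n(v)\ell_n+\varepsilon_nW_0 .$$
Finally, (2) gives $\varepsilon_n|D\varphi_nv|\le C(|\theta_n(v)|+\varepsilon_n|v|)$. ∎

### 2.2. Proof of part 1

By (4), $\varepsilon_n$ and $\ell_n$ are uniformly Lipschitz. After extraction, $\varepsilon_n,\ell_n,\theta_n,\kappa_n$ converge uniformly to limits $\varepsilon,\ell,\theta,\kappa$, and likewise for the inverse system. By (3), $Z=\{\varepsilon=0\}$. This set is compact, and is nonempty if the system is divergent. On $Z$ the vector $\ell$ is null and nonzero.

In coordinates, an isometry $f$ between metrics with Christoffel symbols $\Gamma,\Gamma'$ satisfies
$$\partial_i\partial_jf^a=\Gamma_{ij}^l\,\partial_lf^a-(\Gamma'^{\,a}_{bc}\circ f)\,\partial_if^b\,\partial_jf^c.\tag{5}$$
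On compact subsets of $M\setminus Z$, the first derivatives of $\varphi_n$ are bounded by (3), and the second derivatives are then bounded by (5). A subsequence converges locally in $C^1$, and hence in $C^{k+1}$ by (5). The same holds for $\varphi_n^{-1}$ off $Z'$.

Since $\varepsilon_n'\circ\varphi_n=\varepsilon_n$, the two limits are mutually inverse isometries between $M\setminus Z$ and $M\setminus Z'$. The lower bound for $\|D\psi\|$ follows from (3), because $\varepsilon$ is Lipschitz.

### 2.3. Proof of part 2

Near a point of $Z$, choose coordinates $(x,t)\in\mathbb R^{m-1}\times\mathbb R$ with $\theta(\partial_t)\neq0$. For large $n$, the hyperplane $\ker\theta_n$ is spanned by fields $X_i=\partial_i+p^n_i\partial_t$. The maps $p^n=(p_i^n)$ are bounded in $C^1$ and converge uniformly to a Lipschitz map $p$.

By (4),
$$d\theta_n(X_i,X_j)=g_n(\nabla^n_{X_i}\ell_n,X_j)-g_n(\nabla^n_{X_j}\ell_n,X_i)=O(\varepsilon_n).$$
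The left side equals $-\theta_n([X_i,X_j])$. Therefore
$$K_{ij}:=X_ip^n_j-X_jp^n_i=O(\varepsilon_n).$$

Let $z\in Z$ lie in a smaller coordinate neighbourhood, and translate so that $z=(0,t_0)$. Solve
$$\partial_sy_n=x\cdot p^n(sx,y_n),\qquad y_n(0,x)=t_0,$$
for $0\le s\le1$ and $|x|<r$, where $r>0$ is independent of $n$ and $z$. The curves $s\mapsto(sx,y_n(s,x))$ are tangent to $\ker\theta_n$. By (4) and Gronwall's inequality,
$$\varepsilon_n(sx,y_n(s,x))\le C\varepsilon_n(z)\longrightarrow0.\tag{6}$$

The functions $e_i=\partial_{x_i}y_n-s\,p_i^n(sx,y_n)$ vanish at $s=0$ and satisfy
$$\partial_se_i=(x\cdot\partial_tp^n)\,e_i+s\sum_jx_jK_{ij}.$$
So $e_i\to0$ uniformly. By continuous dependence, $y_n(1,\cdot)$ converges uniformly to a function $F$. Since $e_i\to0$, the convergence is in $C^1$, and $\partial_iF=p_i(x,F)$. The graph of $F$ passes through $z$, is tangent to $\ell^\perp$, and lies in $Z$ by (6). In particular it is lightlike.

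Along any segment in the $x$ variables, two such functions $F_1,F_2$ solve the same Lipschitz differential equation. Thus
$$|F_1(x)-F_2(x)|\le C|F_1(x')-F_2(x')|$$
for all $x,x'$ in their common domain. The graphs are therefore the plaques of a Lipschitz lamination of $Z$.

Along a $C^1$ curve $\zeta$ in a plaque, the right side of (4) with $v=\dot\zeta$ tends uniformly to zero. The Christoffel symbols converge uniformly, so
$$\nabla_{\dot\zeta}\ell=\kappa(\dot\zeta)\,\ell .\tag{7}$$
Thus $\ell^\perp$ is parallel along each leaf. If $g$ is smooth, then (7) and $\partial_iF=p_i$ express the $x$-derivatives of $(F,\ell)$ as smooth functions of $(x,F,\ell)$, so the leaves are smooth.

### 2.4. Proof of parts 3 and 4

Let $z\in Z$ and $v_n\to v\in T_zM$. By (2),
$$\liminf\bar h_n(D\varphi_nv_n)\ge g(v,v),$$
and $|D\varphi_nv_n|\to\infty$ if $\theta(v)\ne0$. If $\theta(v)=0$, the particular vectors $v_n=v+\theta_n(v)T_n$ lie in $\ker\theta_n$, tend to $v$, and satisfy $\bar h_n(D\varphi_nv_n)\to g(v,v)$. On $\ell^\perp$ the form $g$ is nonnegative and vanishes exactly on $\mathbb R\ell$. This identifies both kinds of approximately stable vectors.

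If $\theta(v)\ne0$, any limit of the unit vectors $D\varphi_nv_n/|D\varphi_nv_n|$ is based in $Z'$ and is strongly approximately stable for the corresponding subsequence of $(\varphi_n^{-1})$. It therefore lies in the null line of a leaf. This proves part 3.

For part 4, put $Y_n=\ell_n-\varepsilon_n^2T_n$. Then $\theta_n(Y_n)=0$ and $g_n(Y_n,Y_n)=\varepsilon_n^2-\varepsilon_n^4$. On a fixed short interval, the integral curves of $Y_n$ starting at $z\in Z$ satisfy $\varepsilon_n\le C\varepsilon_n(z)$, as in (6). They converge to the integral curve of $\ell$ through $z$. By (2), their images under $\varphi_n$ have length tending to zero. The functions $\sigma_n$ are equicontinuous, so $\sigma'$ is constant on the limit curve.

### 2.5. Proof of part 5(a)

Suppose $\emptyset\ne Z\ne M$. Choose an open coordinate ball disjoint from $Z$ whose boundary contains a point $z\in Z$. The plaque through $z$ misses the ball, so it is tangent to the boundary sphere at $z$. The inward vectors at $z$ thus form one side of $\ker\theta$. They include timelike, null and spacelike vectors.

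By Peano's theorem, each inward vector is the initial velocity of a $g$-geodesic $\zeta$. For small $\delta$, the curve $\psi\circ\zeta$ is an $h$-geodesic on $(0,\delta]$ of the same causal type. As $t\to0$, we have $\varepsilon(\zeta(t))\to0$, while $\theta(\dot\zeta(t))$ has a nonzero limit. By the limit of (2), the velocity of $\psi\circ\zeta$ tends to infinity, so this geodesic does not extend to $t=0$.

Hence $h$ is incomplete in all three senses. Since $\emptyset\neq Z'\neq M$, the same is true of $g$.

### 2.6. Proof of part 5(b)

Geodesics of a $C^1$ metric need not be unique. We replace uniqueness by the averaging argument of Cartan and Bochner.

**Lemma 2.** *Let $g$ be $C^1$, let $U\subset M$ be open and connected, and let $f:(U,g)\to(M,g)$ be a $C^2$ local isometry. If $f(p)=p$ and $D_pf=\mathrm{id}$ at some point $p$, then $f=\mathrm{id}$.*

*Proof.* The set of such points $p$ is closed, so it suffices to show that it is open. Take a chart centred at $p$ with bounded Christoffel symbols, and choose $r$ so small that $f$ maps the ball $B_{2r}$ into the chart.

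Integrating (5) along rays, and decreasing $r$ if necessary, we obtain the following bound. Every local isometry $f_1$ from $B_r$ into the chart with $f_1(0)=0$ and $D_0f_1=I$ satisfies $\|Df_1-I\|\le\frac12$. In particular $f_1(B_r)\subset B_{2r}$. By induction, all iterates $f^j$ are defined on $B_r$ and satisfy this bound.

Consequently $A_N=\frac1N\sum_{j=0}^{N-1}f^j$ satisfies $|A_N(x)-A_N(x')|\ge\frac12|x-x'|$ on $B_r$. For $x\in B_{r/2}$,
$$\tfrac12|f(x)-x|\le|A_N(f(x))-A_N(x)|=|f^N(x)-x|/N\longrightarrow0 .$$
So $f$ is the identity near $p$. ∎

**Lemma 3.** *If $Z\ne\emptyset$, no $C^2$ isometry $\Phi:(M,g)\to(M,h)$ agrees with $\psi$ on a nonempty open set.*

*Proof.* Otherwise Lemma 2, applied to $\Phi^{-1}\circ\psi$, gives $\psi=\Phi$ on a component of $M\setminus Z$. The closure of this component meets $Z$, so $D\psi$ is unbounded on it by part 1. But $D\Phi$ is bounded. ∎

By symmetry we may assume $h_n=h$. Suppose $\emptyset\ne Z\ne M$. Choose $j(n)>n$ so large that the maps $\chi_n=\varphi_n^{-1}\circ\varphi_{j(n)}$ satisfy $\sup\|D\chi_n\|\to\infty$. Since $\chi_n^*g_n=g_{j(n)}$, they form a divergent system with both limits equal to $g$.

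On $M\setminus Z$, however, $\chi_n\to\mathrm{id}$ locally in $C^1$. After extraction, this contradicts Lemma 3 for the new system with $\Phi=\mathrm{id}$. Theorem A is proved. ∎

## 3. Proof of Corollary D

**Part 1.** If $Z=M$, the null line field $\mathbb R\ell$ and a timelike line field are everywhere independent. On $S^{4j+1}$ both are orientable, but this sphere has no two independent vector fields [A]. In dimension three, Zeghib [Z3, Theorem 11] proved that a closed smooth Lorentzian manifold with a $C^0$ foliation by totally geodesic lightlike surfaces is covered by $\mathbb R^3$.

So in both cases $Z\ne M$ for systems with smooth limits. Under either hypothesis of Theorem A(5), it follows that $Z=\emptyset$. A subsequence of $(\varphi_n)$ then converges to a global isometry, which is smooth by (5). Hypothesis (a) gives properness, and (b) gives closed orbits. The failure of the Hausdorff property is Theorem B.

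**Part 2.** Put $\rho_j(v)=(\nabla^j\mathrm{Ric})(v,\dots,v)$. Let $\mathcal R$ be the set of metrics for which $\rho_0,\dots,\rho_{2m-2}$ have no common zero among the nonzero null vectors. This set is invariant, and it is open by compactness.

If $f$ has zero $(j+1)$-jet at the base point of a null vector $v$, replacing $g$ by $e^{2f}g$ preserves $\rho_i(v)$ for $i<j$ and changes $\rho_j(v)$ by $-(m-2)\partial_v^{j+2}f$. The $2m-1$ equations are therefore independent on the space of $2m$-jets. The null directions at a point form an $(m-2)$-sphere, so the excluded jets have codimension at least $m+1$. By Thom transversality, $\mathcal R$ is dense.

Now suppose a system with smooth limit $g$ has $Z\neq\emptyset$. By (7), $R(X,\ell)\ell\in\mathbb R\ell$ for $X$ tangent to a leaf. Thus $X\mapsto R(X,\ell)\ell$ maps each term of
$$T_zM\supset\ell^\perp\supset\mathbb R\ell\supset0$$
into the next, and $\mathrm{Ric}(\ell,\ell)=0$ on $Z$. By (7), the integral curves of $\ell$ in $Z$ are reparametrized geodesics. Differentiating along them gives $\rho_j(\ell)=0$ for all $j$. Hence $g\notin\mathcal R$, and the action on $\mathcal R$ is proper. ∎

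## 4. Proof of Theorem B

### 4.1. A flat tube

We first find a Lorentzian metric on $M$ that equals
$$|dy|^2-dv^2=H(1,0)$$
on an embedded tube $S^1\times\{y\in\mathbb R^{m-1}:|y|\le3\}$. Here $v\in S^1$ and $\alpha=dv$. It suffices to find a line field on $M$ tangent to the circles of the tube. We can then take a Riemannian metric equal to $|dy|^2+dv^2$ on the tube and reverse its sign along the line field.

If $m=2$, then $M$ is a torus or a Klein bottle, and we use the fibres of a fibration over the circle. If $m\ge3$, embed the tube in a ball and take a timelike line field of any given metric. On the tube it is homotopic to $\mathbb R\partial_v$, since $S^{m-1}$ is simply connected. Extend the homotopy to $M$. The resulting metric is in the same component of $\mathcal L(M)$ as the given one.

For a smooth function $w(y)$ supported in $\{|y|<2\}$, put
$$(s_w,\omega_w)=\frac{(1,dw)}{\sqrt{1+|dw|^2}}.\tag{8}$$
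Replace the metric on the tube by $H(s_w,\pm\omega_w)$, and extend $\tau_w$ by the identity. By (1), $\tau_w$ is an isometry between the two resulting metrics. Linear interpolation of $(s_w,\pm\omega_w)$ with $(1,0)$ shows that both remain in the same component.

### 4.2. Proof of part 1

Let $\chi\ge0$ be smooth, supported in $(\frac12,\frac32)$, and equal to $1$ near $1$. With $r=|y|$, set
$$E_n(r)=(r-1)^2+n^{-2},\qquad w_n(y)=-\int_r^\infty\frac{\chi(t)}{E_n(t)}\,dt .$$
Then (8) equals $(E_n,\chi\,dr)/\sqrt{E_n^2+\chi^2}$, which converges in $C^\infty$. We obtain a divergent $C^\infty$ system with $\varphi_n=\tau_{w_n}$ and $Z=S^1\times\{r=1\}$.

To make the limits non-isometric, we insert a marker. Take a small coordinate ball $N$ in $S^1\times\{2<r<3\}$. On $N$ all the metrics are the Minkowski metric, and $\varphi_n=\mathrm{id}$. Choose a closed $m$-simplex $\Delta\subset N$ whose edges have pairwise distinct Lorentzian squared lengths. Let $b_0,\dots,b_m$ be its barycentric coordinates, and put
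$$\rho=\exp\big(-1/(b_0\cdots b_m)\big)$$
in the interior of $\Delta$, with $\rho=0$ elsewhere. Multiply all the metrics by $e^{2t\rho}$, where $t>0$. We still have a system, and we again call its limits $g,h$.

The scalar curvature is analytic in the interior of $\Delta$. It does not vanish identically there. Otherwise $e^{(m-2)t\rho/2}-1$, or $\rho$ when $m=2$, would be a nonzero compactly supported solution of the wave equation on Minkowski space. Hence $\Delta$ is a connected component of the support of the curvature tensor, both for $g$ and for $h$.

The volume of $\Delta$ increases strictly with $t$. The other components of the support of the curvature of $h$ do not depend on $t$, and only countably many have positive volume. Choose $t$ so that none has the same volume as $\Delta$.

Suppose $\Phi^*h=g$. Then $\Phi(\Delta)=\Delta$. For a small convex open neighbourhood $N'$ of $\Delta$, the set $N'\setminus\Delta$ is connected and is mapped isometrically into $N\setminus\Delta$. So $\Phi$ agrees there with an affine isometry of Minkowski space.

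By continuity this affine map preserves $\partial\Delta$. It therefore permutes the vertices while preserving the squared edge lengths, and must be the identity. Thus $\Phi=\mathrm{id}=\psi$ on an open set, contradicting Lemma 3.

The classes $[g_n]=[h_n]$ therefore converge to two distinct points of the quotient. ∎

### 4.3. Proof of part 2

Choose an even integer $q\geq2$ with $q/(q+1)>a$. Write $y=(x,t)\in\mathbb R^{m-2}\times\mathbb R$ and $X=(x,\delta)$, where $\delta$ is a real parameter. Define $W(X,t)$ by
$$P(X,W):=W^{q+1}+|X|^qW=t .$$
The function $W$ is continuous, and is smooth away from $(X,t)=0$.

The map $G(X,t)=(\nabla P)(X,W(X,t))$ satisfies $G(\lambda X,\lambda^{q+1}t)=\lambda^qG(X,t)$ for $\lambda>0$. Hence $\partial_XG$ is locally bounded and $|\partial_tG|\le C|t|^{-1/(q+1)}$. So $G$ is locally Hölder with exponent $q/(q+1)$.

Let $w_n(y)=\chi_0(y)W(x,1/n,t)$, where $\chi_0$ is a cutoff supported in $\{|y|<2\}$ and equal to $1$ near $0$. Near $y=0$, the pair (8) is
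$$\frac{(P_W,\ dt-P_x\cdot dx)}{\sqrt{1+|P_x|^2+P_W^2}},$$
which is a smooth function of $G$. Away from $y=0$, the functions $w_n$ converge smoothly.

The metrics are therefore bounded in $C^{0,q/(q+1)}$ and converge uniformly, so they converge in $C^{0,a}$. The limits are Lorentzian because (8) has unit length. Finally, $|dw_n(0)|=n^q$, so the blow-up locus is $S^1\times\{0\}$. ∎

## 5. Proof of Theorem C

Closed simply connected manifolds of dimension 2 or 4 have positive Euler characteristic, and so carry no Lorentzian metric. Dimension 3 was excluded in §3. Now let $m\ge6$.

The maps $\tau_w$ cannot blow up everywhere, because $w$ has critical points. We will replace $dw$ by a nowhere vanishing form which is not closed, and compensate for its differential by a twist of the base.

### 5.1. The manifold

Put $d=m-2\ge4$ and $\Sigma=T^2\times S^{d-2}$, with coordinates $x,y$ on $T^2$.

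**Lemma 4.** *There is a compact manifold $B_1$ with boundary $\Sigma$ such that:*

- *$x$ extends to a fibration $B_1\to S^1$ with simply connected fibre;*
- *the circle bundle over $\Sigma$ with Euler class $[dx\wedge dy]$ extends over $B_1$.*

*Proof.* Let
$$F_0=(S^1_y\times D^{d-1})\,\#\,(S^2\times S^{d-2}),$$
with the connected sum taken in the interior, away from the core circle. This manifold is spin, and the core generates its fundamental group. The class $[dy]$ extends to $F_0$. The second summand provides a class $\xi\in H^2(F_0;\mathbb Z)$ which vanishes on the boundary and takes the value $1$ on a 2-sphere. Over $S^1_x\times F_0$, take the circle bundle with Euler class $e=[dx]\smile[dy]+\xi$.

Start with the map $c:T^2\to F_0$ given by $c(x,y)=(y,0)$. Modify it on a small disc by adding a sphere on which $\xi=-1$. Then $e$ vanishes on the torus $\hat c(x,y)=(x,c(x,y))$.

After a generic perturbation, every loop $c(x,\cdot)$ is embedded. Indeed, a double point imposes $d\ge4$ conditions on three parameters, and a zero of $\partial_yc$ imposes $d$ conditions on two.

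Now $\hat c$ is an embedding. Its normal bundle has rank $d-1\ge3$ and vanishing first and second Stiefel–Whitney classes, so it is trivial. Hence $\hat c$ has a tubular neighbourhood $S^1_x\times S^1\times D^{d-1}$ compatible with the projection to $S^1_x$. Replace this neighbourhood by $S^1_x\times D^2\times S^{d-2}$, and call the result $B_1$.

In each fibre, this surgery kills the generator of the fundamental group. The circle bundle is trivial on the removed piece, so it extends over the new one. ∎

Let $B_2$ be a second copy of $B_1$. Identify its boundary with $\Sigma$ using $(x,y)\mapsto(y,-x)$. This preserves $dx\wedge dy$, and the fibration of $B_2$ now extends $y$. Set
$$B=B_1\cup(\Sigma\times[-2,2])\cup B_2,$$
and let $u$ be the coordinate on $[-2,2]$.

The $x$-circle generates $\pi_1(B_1)$ and is trivial in $B_2$. The $y$-circle generates $\pi_1(B_2)$ and is trivial in $B_1$. By van Kampen's theorem, $B$ is simply connected.

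The circle bundles glue to a principal bundle $M\to B$ with $\dim M=m$. The fibre generates $\pi_1(M)$, so this group is cyclic. Over $T^2\times\{\mathrm{pt}\}$ the Euler number is one, so the fibre is a commutator. Hence $M$ is simply connected.

Choose a connection $\alpha$ whose curvature $\Omega=d\alpha$ equals $dx\wedge dy$ on the collar $\Sigma\times[-2,2]$. Choose a Riemannian metric $\gamma$ on $B$ equal to $dx^2+dy^2+g_{S^{d-2}}+du^2$ there.

### 5.2. The diffeomorphisms

Let $b(u)$ be smooth, with $b=0$ for $u\le-1$ and $b=1$ for $u\ge1$. Let $\chi(u)\in[0,1]$ be smooth, supported in $(-2,2)$, and equal to $1$ on $[-1,1]$.

Define a 1-form $\eta$ on $B$ to be $dx$ on $B_1$, $dy$ on $B_2$, and $(1-b)\,dx+b\,dy$ on the collar. Define $f_n\in\mathrm{Diff}(B)$ on the collar by
$$(x,y)\longmapsto(x+nb(u),\ y+nb(u)),$$
with the other coordinates fixed. Since $n$ is an integer, $f_n$ extends by the identity. Direct computation gives
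$$f_n^*\Omega=\Omega+n\,d\eta,\qquad f_n^*\gamma=\gamma+du\,\sigma_n,$$
where
$$\sigma_n=2nb'\,(dx+dy)+2n^2b'^2\,du .$$

Put
$$r_n=1-\chi+n^{-3},\qquad s_n=r_n/n,\qquad \omega_n=r_n\eta+\chi\,du .$$
Then $s_n\to0$ and $\omega_n\to\omega=(1-\chi)\eta+\chi\,du$ in $C^\infty$. The form $\omega$ vanishes nowhere: it has a nonzero $du$ component where $\chi>0$, and it is the differential of a fibration where $\chi=0$. Also $s_n\circ f_n=s_n$.

Since $\chi/r_n$ depends only on $u$, we have $d(\omega_n/s_n)=n\,d\eta$. So the connection $\alpha+\omega_n/s_n$ has curvature $f_n^*\Omega$. Over a simply connected base, two circle bundles with connection having the same curvature are isomorphic, because their difference is flat. Hence $f_n$ lifts to a bundle automorphism $\varphi_n$ of $M$ with
$$\varphi_n^*\alpha=\alpha+\omega_n/s_n .$$
As $|\omega_n|\ge c$ for large $n$ and $s_n\le2/n$, it follows that $\min_M\|D\varphi_n\|\to\infty$.

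### 5.3. The metrics

Define
$$\tilde\omega_n=(f_n^{-1})^*(\omega_n-s_n\sigma_n),\qquad h_n=H(s_n,\tilde\omega_n),\qquad g_n=\varphi_n^*h_n .$$
Then
$$\begin{aligned}
g_n&=\gamma+du\,\sigma_n+(\alpha+\omega_n/s_n)(-s_n\sigma_n-s_n\alpha)\\
&=H(s_n,-\omega_n)+(du-\omega_n-s_n\alpha)\,\sigma_n .
\end{aligned}$$

Outside $\{|u|\le1\}$ we have $\sigma_n=0$ and $\tilde\omega_n=\omega_n$. On $\{|u|\le1\}$ we have $s_n=n^{-4}$ and $\omega_n=du+n^{-3}\eta$, so
$$\tilde\omega_n-\omega_n=-n^{-2}b'\,du-2n^{-3}b'(dx+dy)+2n^{-2}b'^2\,du$$
and
$$(du-\omega_n-s_n\alpha)\,\sigma_n=-(n^{-3}\eta+n^{-4}\alpha)\,\sigma_n .$$
Both expressions are $O(1/n)$ in every $C^k$ norm. Therefore
$$h_n\to\gamma+\alpha\,\omega,\qquad g_n\to\gamma-\alpha\,\omega\qquad\text{in }C^\infty .$$
The limits are Lorentzian because $\omega$ has no zeros. This is a $C^\infty$ system with $Z=M$ on a simply connected manifold. ∎

## References

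Statements in [M1], [Z1] and [Z2] are cited from the arXiv versions.

[A] J. F. Adams, *Vector fields on spheres*, Ann. of Math. 75 (1962), 603–632.

[D] G. D'Ambra, *Isometry groups of Lorentz manifolds*, Invent. Math. 92 (1988), 555–565.

[DG] G. D'Ambra and M. Gromov, *Lectures on transformation groups: geometry and dynamics*, Surveys in Differential Geometry 1 (1991), 19–111.

[F1] C. Frances, *Lorentz dynamics on closed 3-manifolds*, arXiv:1804.08695.

[F2] C. Frances, *Isometry group of Lorentz manifolds: a coarse perspective*, arXiv:2102.09213.

[HE] S. W. Hawking and G. F. R. Ellis, *The Large Scale Structure of Space-Time*, Cambridge University Press, 1973.

[M1] P. Mounoud, *Dynamical properties of the space of Lorentzian metrics*, Comment. Math. Helv. 78 (2003), 463–485; arXiv:math/0110082.

[M2] P. Mounoud, *Metrics without isometries are generic*, arXiv:1403.0182.

[Z1] A. Zeghib, *Isometry groups and geodesic foliations of Lorentz manifolds, Part I*, Geom. Funct. Anal. 9 (1999), 775–822; arXiv:dg-ga/9711015.

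[Z2] A. Zeghib, *Isometry groups and geodesic foliations of Lorentz manifolds, Part II*, Geom. Funct. Anal. 9 (1999), 823–854; arXiv:dg-ga/9711020.

[Z3] A. Zeghib, *Geodesic foliations in Lorentz 3-manifolds*, Comment. Math. Helv. 74 (1999), 1–21.
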